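\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Sp}{{\mathbf S}^{n-1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Optimal decay for wave operators]
{The optimal decay of the potential for $L^p$ bounds on Schr\"odinger wave operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a bounded, radially decreasing, short range potential in dimension $n\ge3$,
we prove that the wave operators are bounded on some $L^p$ with $p\ne2$ if and only if the
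potential is $O(|x|^{-2})$. The unboundedness is proved in every dimension, for
a large class of slowly decaying potentials with no sign, symmetry or smoothness.
For $n\ge3$ we also show that every nonzero $C^2$ homogeneous tail of order
$-\sigma$, $0<\sigma<2$, destroys the $L^1\to L^\infty$ dispersive estimate.
\end{abstract}

\maketitle

\section{Introduction}

Wave operators are one of the main tools for transferring estimates from the
free Schr\"odinger equation to a perturbed one.

Let $H_0=-\Delta$ and $H=-\Delta+V$ on $L^2(\R^n)$. Suppose that $V$ is real and of short
range, i.e. $V(x)=O(|x|^{-1-\delta})$ at infinity for some $\delta>0$. Then the strong limits
$$W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}$$
exist, are isometries, and satisfy
\begin{equation}\label{inter}
F(H)W_\pm=W_\pm F(H_0)
\end{equation}
for bounded Borel functions $F$. In order to use \eqref{inter} outside $L^2$ one needs the estimate
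\begin{equation}\label{Lp}
\|W_\pm f\|_{L^p}\le C\|f\|_{L^p},\qquad \forall f\in L^2\cap L^p .
\end{equation}
For instance, let $P_+$ be the spectral projection of $H$ on $(0,\infty)$. If $W_\pm$ has the same range as $P_+$
and \eqref{Lp} holds for $p=\infty$, then
\begin{equation}\label{disp}
\|e^{-itH}P_+f\|_{L^\infty}\le C|t|^{-\frac n2}\|f\|_{L^1}.
\end{equation}

Since the $L^2$ theory only requires decay faster than $|x|^{-1}$, one would like to know
how much decay is needed for \eqref{Lp} when $p\neq2$.

Sufficient conditions have been studied since the work of Yajima \cite{Y1};
see \cite{B}, \cite{BS}, \cite{DF}, \cite{FY}, \cite{We}, \cite{Y2} among many others.
Suppose that zero is neither an eigenvalue nor a resonance. For $n=3$, Beceanu \cite{B}
proved \eqref{Lp} for all $p$ in a scaling invariant class, which contains $\jb{x}^{-2-\ep}$
but not $\jb{x}^{-2}$. For $n=1$ and $1<p<\infty$ it is enough that $\jb{x}V\in L^1$ \cite{DF}.
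For large potentials in higher dimensions, \cite{Y1} and \cite{FY} assume decay faster than $|x|^{-n-2}$.
The stationary wave operators of the explicit potential $a|x|^{-2}$ are treated in \cite{MSZ}.

Less is known in the opposite direction. In \cite{EGG} it is shown that for $n\ge4$ a rough compactly
supported potential can violate \eqref{Lp} for large $p$. The closest result on decay is due to
Goldberg, Vega and Visciglia \cite{GVV}. They disproved the Strichartz estimates for nonnegative
potentials, homogeneous of order $-\sigma>-2$, that vanish nondegenerately along a ray. When $\sigma>1$ this rules out
\eqref{Lp} with $p>2$ for those potentials. That argument gives nothing for $p<2$. Nor can it apply to the
model potential $\jb{x}^{-\sigma}$, for which the Strichartz estimates are true when $n\ge3$ \cite{M}.
Even \eqref{disp} holds for some slowly decaying potentials: see \cite{HT} for negative
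potentials on the line, and \cite{BTVZ} for radial data and the repulsive Coulomb potential.

We shall prove that the threshold for \eqref{Lp} is exactly $|x|^{-2}$, and that slower decay is an obstruction for
each individual potential whose tail does not average out to zero. The last property is made precise as follows.

\begin{definition}\label{def}
The potential $V$ has a \emph{slow tail} if there are $\delta>0$, $R_j\to\infty$ and $\ep_j>0$,
with $\ep_jR_j^2\to\infty$, such that the functions $V_j(x)=\ep_j^{-1}V(R_jx)$ satisfy
\begin{equation}\label{env}
|V_j(x)|\le|x|^{-1-\delta},\qquad |x|>1,
\end{equation}
and do not tend to zero as distributions on $\{|x|>1\}$.
\end{definition}

Local singularities play no role in our negative results. Unless otherwise stated, $V$ is real and bounded outside some
ball $\{|x|\le r_0\}$, and $H$ is any self-adjoint operator on $L^2(\R^n)$ that extends
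$-\Delta+V$ from $C_c^\infty(\{|x|>r_0\})$. Our main result is the following.

\begin{thm}\label{main}
Let $n\ge1$ and let $V$ have a slow tail. Then \eqref{Lp} is false, both for $W_+$ and for $W_-$,
for every $p\in[1,\infty]$ with $p\ne2$.
\end{thm}

\begin{remark}
Let $V(x)=O(|x|^{-\sigma})$ with $1<\sigma<2$. Then $V$ has a slow tail unless $R^\sigma V(R\,\cdot)\to0$
as distributions on $\R^n\setminus\{0\}$. It is enough, for example, that $V\ge c|x|^{-\sigma}$, or that $V\le-c|x|^{-\sigma}$,
for large $x$ in one open cone. In particular the theorem applies to $a\jb{x}^{-\sigma}$ for every real $a\ne0$.
\end{remark}

The condition $\ep_jR_j^2\to\infty$ cannot be weakened, as the next theorem shows.

\begin{thm}\label{pos}
For $n\ge3$ there is $\eta=\eta(n)>0$ with the following property. Let $V$ be radial, with
$0\le V(x)\le A|x|^{-2}$ for some $A<\infty$, and let $H$ be the form sum of $-\Delta$ and $V$.
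Then \eqref{Lp} holds whenever $|\frac1p-\frac12|<\eta$.
\end{thm}

\begin{cor}\label{iff}
Let $n\ge3$ and $V(x)=m(|x|)$, where $m$ is bounded, nonincreasing and of short range.
Then the following are equivalent:
\begin{enumerate}
\item \eqref{Lp} holds for some $p\ne2$;
\item \eqref{Lp} holds for all $p$ in a neighborhood of $2$;
\item $m(r)=O(r^{-2})$ as $r\to\infty$.
\end{enumerate}
\end{cor}

\begin{remark}
We do not determine the largest interval of exponents in Theorem \ref{pos}. Radial symmetry is used
only in Lemma \ref{res}, and it can be dropped when $A$ is small.
\end{remark}

Theorem \ref{main} leaves open the possibility that \eqref{disp} holds for some other reason.
For homogeneous tails and $n\ge3$ it does not.

\begin{thm}\label{nodisp}
Let $0<\sigma<2$, $v\in C^2(\Sp)$ and $V_0(x)=|x|^{-\sigma}v(x/|x|)$. Assume that $V$ is $C^1$ for large $|x|$ and that
$$|V-V_0|+|x|\,|\nabla(V-V_0)|=o(|x|^{-\sigma})\quad\hbox{as }|x|\to\infty.$$
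Assume moreover that either $n\ge1$ and $\max v>0$, or $n\ge3$ and $v\not\equiv0$. Then
$$\limsup_{t\to\infty}\ t^{\frac n2}\|e^{-itH}P_+\|_{L^1\to L^\infty}=\infty .$$
\end{thm}

\begin{remark}
By \cite{HT}, the assumption $\max v>0$ cannot be omitted when $n=1$. The case $n=2$, $v\le0$ is not settled here.
\end{remark}

To prove Theorem \ref{main} we look at $W_+$ at distance $R_j$ from the origin and at frequency $\ep_jR_j$.
The wavelength is then much smaller than $R_j$, and the potential changes the phase of a wave by an amount of order one.
In the limit $W_+$ becomes the Fourier multiplier $\exp(ia(\xi/|\xi|)/|\xi|)$ on a half-space, and such a multiplier is bounded only on $L^2$.
This phase is the one of the classical eikonal approximation; compare the high energy limit in \cite{EW}.
Passing to a multiplier by rescaling is a transplantation argument, as in \cite{KST}.
Velocity averaging \cite{GLPS} allows us to do without any regularity of $V$.

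\begin{notation}
We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$, and $m(D)$ for the Fourier multiplier with symbol $m$.
We put $\jb{x}=(1+|x|^2)^{1/2}$, and $p'$ is the exponent conjugate to $p$.
The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$. For $R,h>0$ and $x\in\R^n$ we use the unitary maps
$$(U_Rf)(z)=R^{\frac n2}f(Rz),\qquad (S_xf)(z)=h^{-\frac n2}f\Big(\frac{z-x}h\Big).$$
Conjugation by these maps does not change the norm of an operator on $L^p$.
When $n=1$, the sphere $\{\pm1\}$ carries the counting measure.
\end{notation}

In Section \ref{prel} we compute the limit of the rescaled wave operators.
Theorem \ref{main} is proved in Section \ref{secmain}, Theorem \ref{pos} and Corollary \ref{iff}
in Section \ref{secpos}, and Theorem \ref{nodisp} in Section \ref{secdisp}.

\section{Preliminary Computations}\label{prel}

In this section $V$ has a slow tail and $\Omega=\{|x|>1\}$. After passing to a subsequence we may assume that
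$R_j>r_0$, that
$$h=h_j=(\ep_jR_j^2)^{-1}\le1,$$
and that $V_j$ converges weakly$^*$ in $L^\infty(\Omega)$ to a function $V_\infty\ne0$, which also satisfies \eqref{env}.
We put
$$P_j=h^2R_j^2\,U_{R_j}HU_{R_j}^{-1},\qquad W_j=U_{R_j}W_+U_{R_j}^{-1}.$$
For $u$ in the domain of $P_j$ we have $P_ju=(-h^2\Delta+hV_j)u$ in $\Omega$, in the sense of distributions.
Moreover $W_j$ is the strong limit of $e^{itP_j/h}e^{ith\Delta}$ as $t\to+\infty$, and
$F(P_j)W_j=W_jF(-h^2\Delta)$.

\begin{lem}\label{symbol}
There are functions $w_j(x,\xi)$ on $\Omega\times\R^n$ such that, if $\hat f\in L^2$ has compact support,
\begin{equation}\label{rep}
W_j[f(\cdot/h)](x)=(2\pi)^{-n}\int e^{ix\cdot\xi/h}w_j(x,\xi)\hat f(\xi)\,d\xi,\qquad x\in\Omega .
\end{equation}
They satisfy
\begin{equation}\label{eqw}
-2i\xi\cdot\nabla_xw_j-h\Delta_xw_j+V_jw_j=0 .
\end{equation}
For every compact $K\subset\Omega$, every $\Lambda\ge1$ and all large $j$,
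\begin{equation}\label{bw}
\sup_{x\in K}\int_{|\xi|<\Lambda}\big(|w_j|^2+|h\nabla_xw_j|^2\big)d\xi\le C_\Lambda .
\end{equation}
\end{lem}

\noindent{\bf Proof.}
Let $\hat f$ be supported in $\{|\xi|\le\Lambda\}$ and let $u=W_j[f(\cdot/h)]$. The intertwining property gives
$\|P_j^ku\|\le\Lambda^{2k}h^{n/2}\|f\|$ for every $k\ge0$.

Suppose that the ball of center $x$ and radius $h$ lies in $\Omega$,
and put $u_k(y)=(P_j^ku)(x+hy)$. Then $\|u_k\|\le\Lambda^{2k}\|f\|$ and
$$-\Delta u_k+hV_j(x+hy)u_k=u_{k+1}\quad\hbox{for }|y|<1,\qquad\hbox{with } |hV_j|\le1 .$$
We apply the interior $W^{2,q}$ estimates and the Sobolev embedding to this system a finite number of times, until $q>2n$. This gives
$\|u_0\|_{C^{1,1/2}(|y|<1/2)}\le C_\Lambda\|f\|$.
For any other $x\in\Omega$ the same holds on a smaller ball, with a constant that depends on $x$ and $j$.

Hence $\hat f\mapsto u(x)$ is a bounded functional on $L^2(|\xi|<\Lambda)$, of class $C^1$ in $x$.
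The Riesz representation theorem gives \eqref{rep}, and the bounds for $u_0(0)$ and $\nabla u_0(0)$ give \eqref{bw}.
Finally, $P_ju=W_j[(-\Delta f)(\cdot/h)]$ means that
$$(-h^2\Delta_x+hV_j-|\xi|^2)(e^{ix\cdot\xi/h}w_j)=0,$$
and this is \eqref{eqw}.
\hfill$\Box$

\vspace{0.2cm}

By \eqref{bw} we may assume that $w_j$ converges weakly in $L^2_{loc}(\Omega\times\R^n)$ to a function $w$.

\begin{lem}\label{transport}
We have $2\xi\cdot\nabla_xw=-iV_\infty w$ in $\Omega\times\R^n$.
\end{lem}

\noindent{\bf Proof.}
We have to pass to the limit in the product $V_jw_j$ in \eqref{eqw}, and we follow the averaging argument of \cite{GLPS}.
Let $\chi\in C_c^\infty(\Omega)$ and $\psi\in C_c^\infty(\R^n)$. By \eqref{eqw} and \eqref{bw}, the functions $a_j=\chi(x)w_j$ and
\begin{align*}
g_j&=(-2i\xi\cdot\nabla_x-h\Delta_x)a_j\\
&=-\chi V_jw_j-2i(\xi\cdot\nabla\chi)w_j-2h\nabla\chi\cdot\nabla_xw_j-h(\Delta\chi)w_j
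\end{align*}
are bounded in $L^2(\R^n\times\operatorname{supp}\psi)$. Their Fourier transforms in $x$ satisfy
$\hat g_j(\zeta,\xi)=(2\xi\cdot\zeta+h|\zeta|^2)\hat a_j(\zeta,\xi)$.
For $\rho_j(x)=\int a_j(x,\xi)\psi(\xi)d\xi$ the Cauchy--Schwarz inequality gives
$$|\hat\rho_j(\zeta)|^2\le\int\frac{|\psi(\xi)|^2\,d\xi}{1+(2\xi\cdot\zeta+h|\zeta|^2)^2}
\ \int_{\operatorname{supp}\psi}\big(|\hat a_j|^2+|\hat g_j|^2\big)d\xi .$$
Integrating first in the direction of $\zeta$, we see that the first factor is at most $C\jb{\zeta}^{-1}$, uniformly in $h$.
Thus $\rho_j$ is bounded in $H^{1/2}(\R^n)$. Its support lies in a fixed compact set, so it converges strongly in $L^2$.
Therefore
$$\iint V_jw_j\,\chi(x)\psi(\xi)\,dxd\xi=\int V_j\rho_j\,dx\longrightarrow\iint V_\infty w\,\chi(x)\psi(\xi)\,dxd\xi .$$
The other terms of \eqref{eqw} pass to the limit by weak convergence.
\hfill$\Box$

\vspace{0.2cm}

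Next we introduce the isometries $T_{j,x}=S_x^{-1}W_jS_x$. If $\hat f\in C_c^\infty$ and $x+hy\in\Omega$, then \eqref{rep} gives
$$(T_{j,x}f)(y)=(2\pi)^{-n}\int e^{iy\cdot\xi}w_j(x+hy,\xi)\hat f(\xi)\,d\xi .$$
Let $\chi\in C_c^\infty(\Omega)$ and $g\in C_c^\infty(\R^n)$. We replace $x$ by $x-hy$, and note that
$\chi(x-hy)\to\chi(x)$ uniformly for $y\in\operatorname{supp}g$. It follows that
\begin{equation}\label{limit}
\lim_{j\to\infty}\int\chi(x)(T_{j,x}f,g)\,dx=\int\chi(x)\,(w(x,D)f,g)\,dx .
\end{equation}
Here $x$ is a parameter, and $w(x,D)$ is the Fourier multiplier with symbol $w(x,\cdot)$.
Since $\chi$ is arbitrary and $f,g$ may run through countable dense sets, \eqref{limit} shows in particular that $|w|\le1$ almost everywhere.

\begin{lem}\label{formula}
For almost every $(x,\xi)$ with $x\in\Omega$ and $x\cdot\xi>0$ we have
\begin{equation}\label{wform}
w(x,\xi)=\exp\Big(\frac i{|\xi|}\,a\Big(x,\frac\xi{|\xi|}\Big)\Big),\qquad
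a(x,\omega)=\frac12\int_0^\infty V_\infty(x+s\omega)\,ds .
\end{equation}
\end{lem}

\noindent{\bf Proof.}
Let $B$ be an open ball such that $\xi\cdot\xi'>0$ for all $\xi,\xi'\in\overline B$, and let
$$\Gamma=\{x\in\Omega:\ x\cdot\xi>0\ \ \forall\xi\in\overline B\}.$$
Countably many sets $\Gamma\times B$ cover the region in the statement, so it is enough to consider one of them.
There is $c>0$ such that
$$x+2t\xi\in\Gamma\quad\hbox{and}\quad|x+2t\xi|\ge2c(|x|+t),\qquad\forall(x,\xi)\in\Gamma\times B,\ t\ge0 .$$

Let $\hat f\in C_c^\infty(B)$, let $x\in\Gamma$ with $c|x|>2$, and put
$$u(t,z)=(e^{ith\Delta}S_xf)(z)=(2\pi)^{-n}h^{-\frac n2}\int e^{i((z-x)\cdot\xi-t|\xi|^2)/h}\hat f(\xi)\,d\xi .$$
If $|z|\le c(|x|+t)$, then $|z-x-2t\xi|\ge c(|x|+t)$ on $B$. Integration by parts gives, for every $N$,
\begin{equation}\label{nonstat}
|u(t,z)|+|h\nabla u(t,z)|\le C_{N,f}\,h^{N-\frac n2}(|x|+t)^{-N},\qquad|z|\le c(|x|+t).
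\end{equation}

Let $J$ be a smooth function that vanishes near $\{|z|\le1\}$ and equals $1$ for $|z|\ge2$.
Since $\|(1-J)u(t)\|\to0$ as $t\to\infty$, Cook's method gives
$$W_jS_xf-JS_xf=i\int_0^\infty e^{itP_j/h}\big(V_jJ-2h\nabla J\cdot\nabla-h\Delta J\big)u(t)\,dt .$$
Where $|z|\le c(|x|+t)$ we use \eqref{nonstat}. Elsewhere $J=1$ and $|V_j|\le(c(|x|+t))^{-1-\delta}$. Hence
$$\|T_{j,x}f-f\|\le C_B|x|^{-\delta}\|f\|+C_fh,$$
where $C_B$ does not depend on $f$. By \eqref{limit}, for almost every such $x$ the multiplier $w(x,D)-1$ has norm at most $C_B|x|^{-\delta}$
on functions with frequencies in $B$. In other words
\begin{equation}\label{bc}
|w(x,\xi)-1|\le C_B|x|^{-\delta}\quad\hbox{for a.e. }(x,\xi)\in\Gamma\times B\hbox{ with }c|x|>2 .
\end{equation}

On the other hand, by Lemma \ref{transport}, for each $t>0$ and almost every $(x,\xi)\in\Gamma\times B$,
$$w(x,\xi)=\exp\Big(i\int_0^tV_\infty(x+2s\xi)\,ds\Big)\,w(x+2t\xi,\xi).$$
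We let $t\to\infty$ along the integers and use \eqref{bc}.
\hfill$\Box$

\section{Proof of Theorem \ref{main}}\label{secmain}

It is classical that $e^{it\phi}$ cannot be an $L^p$ multiplier uniformly in $t$ if $p\neq2$ and $\phi$ is smooth and not affine \cite{Ho}.
We need a variant in which the dependence on the angle is only measurable.

\begin{lem}\label{mult}
Let $\Sigma\subset\Sp$ be open and let $a\in L^\infty(\Sigma)$ be real and not almost everywhere zero.
Assume that $m\in L^\infty(\R^n)$ and that $m(\xi)=\exp(ia(\xi/|\xi|)/|\xi|)$ for almost every $\xi$ with $\xi/|\xi|\in\Sigma$.
Then $m(D)$ is unbounded on $L^p$ for every $1<p<\infty$, $p\ne2$.
\end{lem}

\noindent{\bf Proof.}
Suppose that $m(D)$ has norm $M<\infty$ on $L^p$. By duality we may take $p<2$.
After a rotation, $(0,\dots,0,1)\in\Sigma$ is a Lebesgue point of $a$, with value $a_0\neq0$.

The symbols $m(s\xi',\xi_n)$, $s>0$, define multipliers with the same norm $M$. As $s\to0$ they converge to
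$e^{ia_0/\xi_n}$ in $L^2_{loc}(\{\xi_n>0\})$. By Fatou's lemma,
$$\|e^{ia_0/D_n}f\|_{L^p}\le M\|f\|_{L^p}\qquad\hbox{if }\hat f\in C_c^\infty(\{\xi_n>0\}).$$
Fix $g\ne0$ on $\R$ with $\hat g\in C_c^\infty((1,2))$, and take $f(x)=f_0(x')g(x_n/t)$. After a change of variables, we find that
$g_t=e^{ita_0/D}g$ satisfies $\|g_t\|_{L^p(\R)}\le M\|g\|_{L^p(\R)}$ for all $t>0$.

The second derivative of $1/\xi$ does not vanish on $[1,2]$, so van der Corput's lemma gives
$\|g_t\|_{L^\infty}\le Ct^{-1/2}$. Therefore
$$\|g\|^2=\|g_t\|^2\le\|g_t\|_{L^\infty}^{2-p}\|g_t\|_{L^p}^p\longrightarrow0\quad\hbox{as }t\to\infty,$$
which is a contradiction.
\hfill$\Box$

\vspace{0.3cm}

\noindent{\bf Proof of Theorem \ref{main}.}
Complex conjugation exchanges the two wave operators and preserves our assumptions on $H$, so we consider only $W_+$.
Suppose that \eqref{Lp} holds for some $p\neq 2$. By interpolation with $L^2$ we may assume that $1<p<\infty$.
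If $M$ is the constant in \eqref{Lp}, then
$$|(T_{j,x}f,g)|\le M\|f\|_{L^p}\|g\|_{L^{p'}}\qquad\hbox{for all }j\hbox{ and }x.$$
We apply \eqref{limit} with $f$ and $g$ in countable dense subsets of $L^2\cap L^p$ and $L^2\cap L^{p'}$.
It follows that $w(x,D)$ is bounded on $L^p$ for almost every $x\in\Omega$.

By Lemmas \ref{formula} and \ref{mult}, the function $a(x,\omega)$ must then vanish for almost every $(x,\omega)\in\Omega\times\Sp$
with $x\cdot\omega>0$. On this set we have $2\omega\cdot\nabla_xa=-V_\infty$ in the sense of distributions.
Hence, for almost every $\omega$, $V_\infty=0$ on $\{x\in\Omega:x\cdot\omega>0\}$. This contradicts $V_\infty\ne0$.
\hfill$\Box$

\section{Proof of Theorem \ref{pos} and of Corollary \ref{iff}}\label{secpos}

In this section $n\ge3$ and $V$ is as in Theorem \ref{pos}. Constants depend on $V$ only through $A$.
They are therefore unchanged when $V$ is replaced by $R^2V(R\,\cdot)$.
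As in \cite{Y1}, we start from the stationary formula for the wave operator. We put
$$b=|x|^2V,\qquad R_0(\la)=(H_0-\la^2)^{-1},\qquad K(\la)=|x|^{-1}R_0(\la)|x|^{-1}$$
for $\operatorname{Im}\la>0$, and we use the same symbols for the boundary values at $\la>0$.
We denote by $E(\la)=\delta(|D|-\la)$ the spectral density of $|D|$. The following facts are known.

\begin{itemize}
\item[(a)] For $s>3/4$ the operator $\jb{x}^{-s}R_0(\la)\jb{x}^{-s}$ is locally H\"older continuous of order $1/4$, in norm, on
$\{\operatorname{Im}\la\ge0,\ \la\ne0\}$. For $\frac1{16}\le\la\le16$ and $R\geq 1$ we have
$\|E(\la)f\|_{L^2(|x|<R)}\le CR^{1/2}\|\hat f(\la\,\cdot)\|_{L^2(\Sp)}$. See \cite{A}, \cite{AH}, \cite{Ya}.
\item[(b)] Let $\tilde\varphi\in C_c^\infty((0,\infty))$ and $\Phi_k=\tilde\varphi(2^{-k}\sqrt H)$, $k\in\mathbf Z$.
Since $V\ge0$, the heat kernel of $H$ is dominated by the free one. The kernel bounds and the multiplier theorem of \cite{He}, \cite{DOS} then give
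$$|\Phi_k(x,y)|\le C_N2^{kn}\jb{2^k(x-y)}^{-N},\qquad
\Big\|\sum_k\Phi_kg_k\Big\|_{L^q}\le C_q\|(g_k)\|_{L^q(\ell^2)}$$
for all $N$ and $1<q<\infty$.
\item[(c)] The Hardy--Littlewood maximal operator of a doubling measure is bounded on $L^q(\ell^2)$ for $1<q<\infty$. See \cite{FS}, \cite{GLY}.
\end{itemize}

We fix a real radial function $\psi\in C_c^\infty(\{\frac1{16}<|\xi|<16\})$ that equals $1$ for $\frac18\le|\xi|\le8$.

\begin{lem}\label{res}
The operator $1+K(\la)b$ is invertible on $L^2$ for all $\la>0$. The family $T(\la)=b(1+K(\la)b)^{-1}$ is uniformly bounded,
and it is H\"older continuous of order $1/4$ on $[\frac14,4]$.
\end{lem}

\noindent{\bf Proof.}
For $\la$ near $[\frac14,4]$ with $\operatorname{Im}\la\ge0$ we write $K=K'+K''$, where
$$K'=|x|^{-1}\psi(D)R_0(\la)\psi(D)|x|^{-1},\qquad K''=|x|^{-1}(1-\psi(D)^2)R_0(\la)|x|^{-1}.$$
The operator $\jb{x}^{7/8}\psi(D)|x|^{-1}$ is compact. By (a), $K'$ is compact and H\"older continuous of order $1/4$.
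By Hardy's inequality $K''$ is bounded and analytic in $\la$. We also have
$$T(\la)-T(\mu)=T(\la)(K(\mu)-K(\la))T(\mu).$$
So it is enough to bound the inverse of $1+K(\la)b$, and by scaling we may take $\la=1$.

We decompose into spherical harmonics. On those of degree $\ell$, $H_0$ is equivalent to $-\partial_r^2+(\nu^2-\frac14)r^{-2}$
on $L^2(0,\infty)$, where $\nu=\ell+\frac{n-2}2\ge\frac12$. On this subspace $|x|^{-1}|D|^{-1}$ has norm at most $1/\nu$,
so $K''$ has norm $O(\nu^{-2})$. The norm of $K'$ on this subspace tends to zero as $\ell\to\infty$, by compactness.
A Neumann series therefore takes care of all $\ell\ge\ell_0(A,n)$.

Fix $\ell<\ell_0$ and suppose that $(1+Kb)g=f$. Then $u=-R_0(1)(bg/r)$ satisfies $g=f+u/r$ and
\begin{equation}\label{ode}
-u''+Qu-u=\frac Fr,\qquad F=-bf,\qquad 0\le Q=\frac{\nu^2-\frac14+b}{r^2}\le\frac C{r^2}.
\end{equation}
We have $u/r\in L^2$ and $u'\in L^2(0,1)$, so $u'\bar u\to0$ along a sequence $r\to0$.
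Since $bg/r\in L^1(1,\infty)$, the formula for the outgoing free Green function shows that
$u=\gamma e^{ir}+o(1)$ and $u'=i\gamma e^{ir}+o(1)$ at infinity, for some $\gamma\in\mathbf C$.

We multiply \eqref{ode} by $\bar u$ and integrate. The imaginary part gives $|\gamma|^2\le\|F\|\,\|u/r\|$.
Gronwall's inequality, applied from infinity, gives
$$\sup_{r\ge1/4}(|u|+|u'|)\le C(|\gamma|+\|F\|).$$
On $(0,\frac14)$ we take the real part instead, and use $Q\ge0$ and Hardy's inequality:
$$\Big(\frac14-\frac1{16}\Big)\int_0^{1/4}\frac{|u|^2}{r^2}dr\le\int_0^{1/4}(|u'|^2-|u|^2)dr
\le|u'(\tfrac14)u(\tfrac14)|+\|F\|\,\|u/r\| .$$
The three estimates together give $\|u/r\|^2\le C(\|F\|\,\|u/r\|+\|F\|^2)$, and hence $\|g\|\le C\|f\|$.

The same bound holds when $b$ is replaced by $sb$, uniformly for $0\le s\le1$.
By the method of continuity $1+Kb$ is invertible on this subspace, with an inverse of norm at most $C$.
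\hfill$\Box$

\vspace{0.2cm}

For $\operatorname{Im}\la>0$ we have $(H-\la^2)^{-1}V=R_0(\la)|x|^{-1}T(\la)|x|^{-1}$. We have just seen that $K$ and $T$
are continuous in norm up to $\la>0$. Thus $|x|^{-1}$ is locally smooth on $(0,\infty)$, in the sense of Kato, for both $H_0$ and $H$.
The stationary formula (see \cite{K}, \cite{Ya}) then reads
\begin{equation}\label{stat}
W_-f=f-\int_0^\infty R_0(\la)|x|^{-1}T(\la)|x|^{-1}E(\la)f\,d\la,\qquad\hat f\in C_c^\infty(\R^n\setminus\{0\}).
\end{equation}

Choose a real $\varphi\in C_c^\infty((\frac12,2))$ with $\sum_k\varphi(2^{-k}\la)^2=1$ for $\la>0$, and take $\tilde\varphi=1$ on its support.
Taking differences of mollifications at the scales $2^{-d-2}$, we can write $\varphi T=\sum_{d\ge0}T_d$. Here $T_d$ is supported in $[\frac14,4]$ and
\begin{equation}\label{Td}
\|\partial_\la^NT_d(\la)\|\le C_N2^{d(N-\frac14)},\qquad N\ge0 .
\end{equation}
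We also write $|x|^{-1}=\sum_{l\ge0}\chi_l$, where $\chi_0$ is the restriction of $|x|^{-1}$ to $\{|x|<1\}$ and $\chi_l$ is its restriction to
$\{2^{l-1}\le|x|<2^l\}$. For $\alpha=(l,m,d)$ we put $|\alpha|=l+m+d$ and
$$Z^\alpha=\int R_0(\la)\chi_lT_d(\la)\chi_mE(\la)\,d\la .$$
By \eqref{stat},
\begin{equation}\label{dec}
W_-\varphi(|D|)=\varphi(|D|)-\sum_\alpha Z^\alpha .
\end{equation}

\begin{lem}\label{pieces}
The following estimates hold:
\begin{equation}\label{gain}
\|Z^\alpha\|_{L^2\to L^2}\le C2^{-\frac{|\alpha|}4},
\end{equation}
\begin{equation}\label{loss}
|(\Phi_0Z^\alpha)(x,y)|\le C2^{5n|\alpha|}\kappa(x,y),\qquad
\kappa(x,y)=(\jb{x}\jb{y})^{-\frac{n-1}2}\jb{|x|-|y|}^{-2n}.
\end{equation}
\end{lem}

\noindent{\bf Proof.}
We shall use that, for $\frac1{16}\le\la\le16$,
\begin{equation}\label{trace}
\|\chi_mE(\la)f\|\le C2^{-\frac m2}\|\hat f(\la\,\cdot)\|_{L^2(\Sp)} .
\end{equation}
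For $m\ge1$ this follows from (a). For $m=0$ it holds because $\chi_0\in L^2$ and $E(\la)f$ is a bounded function.

\vspace{0.2cm}

{\em Proof of \eqref{gain}}

\vspace{0.2cm}

By \eqref{Td} and \eqref{trace}, the norm of $T_d(\la)\chi_mE(\la)f$ in $L^2(d\la\,dx)$ is at most $C2^{-\frac d4-\frac m2}\|f\|$.
By duality it remains to show that
$$\int_{1/4}^4\|\chi_lR_0(\la)^*g\|^2d\la\le C2^{-l}\|g\|^2 .$$
We split $g$ into $(1-\psi(D))g$ and $\psi(D)g$. The operator $R_0(\la)^*(1-\psi(D))$ is bounded from $L^2$ to $H^1$,
and $\|\chi_lu\|\le C2^{-l}\|u\|_{H^1}$. This settles the first part.

For the second part, the resolvent and the spectral density of $H_0$ are Fourier transforms of $e^{itH_0}$, over a half-line and over the whole line respectively.
By Plancherel's theorem in $t$, this part contributes at most
$$C\int_{\R}\|\chi_le^{itH_0}\psi(D)g\|^2dt\le C\int_{1/16}^{16}\|\chi_lE(\la)\psi(D)g\|^2d\la .$$
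We conclude by \eqref{trace}.

\vspace{0.2cm}

{\em Proof of \eqref{loss}}

\vspace{0.2cm}

Let $\rho=2^{|\alpha|}$ and $\frac14\le\la\le4$. By the standard bounds for Bessel functions, the kernels of $R_0(\la)$ and $E(\la)$ at distance $s$ are
$e^{i\la s}c(\la,s)$ and $\sum_\pm e^{\pm i\la s}c_\pm(\la,s)$, where
$$|\partial_\la^Nc|\le C_N(s^{2-n}+s^{-\frac{n-1}2}),\qquad|\partial_\la^Nc_\pm|\le C_N\jb{s}^{-\frac{n-1}2}.$$
Hence for $|z|\le\rho$ we can write
$$R_0(\la)(x,z)=e^{i\la|x|}r(\la,x,z),\qquad E(\la)(z,y)=\sum_\pm e^{\pm i\la|y|}e_\pm(\la,z,y),$$
with
$$\int_{|x'-x|<1}|\partial_\la^Nr(\la,x',z)|\,dx'\le C_N\rho^{N+n}\jb{x}^{-\frac{n-1}2},\qquad
|\partial_\la^Ne_\pm|\le C_N\rho^{N+n}\jb{y}^{-\frac{n-1}2}.$$
The functions $\chi_l$ and $\chi_m$ are supported in $\{|z|\le\rho\}$, and their $L^2$ norms are at most $C\rho^{n/2}$.
By \eqref{Td}, $\chi_l\,\partial_\la^NT_d\,\chi_m$ maps $L^\infty$ to $L^1$ with norm at most $C_N\rho^{N+n}$.

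Where $||x'|\pm|y||\ge1$ we integrate by parts $2n$ times in $\la$ against $e^{i\la(|x'|\pm|y|)}$. We obtain
$$\int_{|x'-x|<1}|Z^\alpha(x',y)|\,dx'\le C\rho^{5n}\kappa(x,y).$$
Since $\kappa(x',y)\le C\jb{x-x'}^{3n}\kappa(x,y)$, the kernel bound in (b) gives \eqref{loss}.
\hfill$\Box$

\vspace{0.3cm}

\noindent{\bf Proof of Theorem \ref{pos}.}
By complex conjugation it is enough to consider $W_-$. Let $\hat f\in C_c^\infty(\R^n\setminus\{0\})$, and put
$\varphi_k=\varphi(2^{-k}|D|)$ and $f_k=\varphi_kf$.

We apply \eqref{dec} to the potential $4^{-k}V(2^{-k}\cdot)$ and scale back. This gives
$W_-\varphi_k=\varphi_k-\sum_\alpha Z_k^\alpha$. The operators $Z^\alpha_k$ satisfy \eqref{gain}, and the kernel of $\Phi_kZ_k^\alpha$
is at most $C2^{5n|\alpha|}2^{kn}\kappa(2^kx,2^ky)$.
By \eqref{inter} we have $W_-f=\sum_k\Phi_k^2W_-\varphi_kf_k$. Hence by (b)
\begin{equation}\label{sum}
\|W_-f\|_{L^p}\le C\|(\Phi_k\varphi_kf_k)\|_{L^p(\ell^2)}+C\sum_\alpha\|(\Phi_kZ_k^\alpha f_k)\|_{L^p(\ell^2)} .
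\end{equation}
By (b) and (c), the first term is at most $C\|(f_k)\|_{L^p(\ell^2)}$.

Let $\mathcal Mg(x)$ be the supremum of the averages of $|g|$ over the sets $\{r_1\le|y|<r_2\}$, $r_1\geq0$, that contain $x$.
For $i\ge0$ the set $\{y:||y|-|x||<2^i\}$ has volume at most $C2^{in}\jb{x}^{n-1}$, while
$$\kappa(x,y)\le C\jb{x}^{1-n}\jb{|x|-|y|}^{-\frac{3n+1}2}.$$
Summing over $i$ and rescaling, we get
$$|\Phi_kZ_k^\alpha g|\le C2^{5n|\alpha|}\mathcal Mg\qquad\hbox{for every }k.$$
Now $\mathcal Mg$ is the maximal function of the spherical mean of $|g|$, taken on $[0,\infty)$ with the doubling measure $r^{n-1}dr$.
By (c) and Minkowski's inequality, $\mathcal M$ is bounded on $L^q(\ell^2)$ for $1<q<\infty$.

Thus the map $(g_k)\mapsto(\Phi_kZ_k^\alpha g_k)$ has norm at most $C2^{5n|\alpha|}$ on $L^{4/3}(\ell^2)$ and on $L^4(\ell^2)$.
By \eqref{gain} it has norm at most $C2^{-|\alpha|/4}$ on $L^2(\ell^2)$.
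If $|\frac1p-\frac12|=\frac\theta4$ with $0\le\theta\le1$, then by interpolation its norm on $L^p(\ell^2)$ is at most
$$C2^{(5n\theta-\frac{1-\theta}4)|\alpha|}.$$
This is summable over $\alpha$ when $\theta<(20n+1)^{-1}$.
The theorem follows from \eqref{sum}, the Littlewood--Paley inequality $\|(f_k)\|_{L^p(\ell^2)}\le C\|f\|_{L^p}$, and density.
\hfill$\Box$

\vspace{0.3cm}

\noindent{\bf Proof of Corollary \ref{iff}.}
Note that $m\ge0$. By Theorem \ref{pos}, (3) implies (2), and (2) clearly implies (1).
By Theorem \ref{main} it remains to prove that $V$ has a slow tail when (3) fails. We select the scales by the method of P\'olya peaks.

Choose $0<\delta<1$ such that $r^{1+\delta}m(r)\to0$, and $\rho_j$ such that $\rho_j^2m(\rho_j)\to\infty$. The function
$$G_j(r)=r^2m(r)(\rho_j+r)^{\delta-1}$$
is bounded, so there is $r_j$ with $G_j(r_j)\ge\frac12\sup G_j$. Comparing with $G_j(\rho_j)$ we find
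$r_j^2m(r_j)\ge\frac14\rho_j^2m(\rho_j)\to\infty$. In particular $r_j\to\infty$.

Put $R_j=r_j/2$ and $\ep_j=8m(r_j)$, so that $\ep_jR_j^2\to\infty$. For $s\ge1$ the inequality $G_j(R_js)\le2G_j(r_j)$ gives
$$m(R_js)\le\frac{8m(r_j)}{s^2}\Big(\frac{\rho_j+R_js}{\rho_j+2R_j}\Big)^{1-\delta}\le\ep_js^{-1-\delta},$$
which is \eqref{env}. Since $m$ is nonincreasing, $V_j\ge\frac18$ on $\{1<|x|<2\}$. Thus $V$ has a slow tail.
\hfill$\Box$

\section{Proof of Theorem \ref{nodisp}}\label{secdisp}

In this section $V$ and $V_0$ are as in Theorem \ref{nodisp}. We denote by $X(\tau;x,\xi)$ the solution in $\R^n\setminus\{0\}$ of
$$\ddot X=-2\nabla V_0(X),\qquad X(0)=x,\quad\dot X(0)=2\xi .$$
This is the flow of the Hamiltonian $|\xi|^2+V_0(x)$, and it is of class $C^1$.

\begin{lem}\label{jac}
Assume that \eqref{disp} holds for all large $t>0$. Then there is $c>0$ such that
\begin{equation}\label{det}
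|\det\partial_\xi X(T;x,\xi)|\ge cT^n
\end{equation}
whenever $|\xi|^2+V_0(x)>0$ and the solution exists on $[0,T]$.
\end{lem}

\noindent{\bf Proof.}
Let $R\to\infty$ and put $h=R^{\frac\sigma2-1}\to0$ and $P=R^\sigma U_RHU_R^{-1}$.
For $|z|>r_0/R$ we have $P=-h^2\Delta+V_R$, where $V_R=R^\sigma V(R\,\cdot)$ tends to $V_0$ in $C^1_{loc}(\R^n\setminus\{0\})$.
We apply \eqref{disp} with $t=ThR^2\to\infty$ and get
\begin{equation}\label{sdisp}
\|e^{-iTP/h}1_{(0,\infty)}(P)\|_{L^1\to L^\infty}\le C(Th)^{-\frac n2}.
\end{equation}

Fix $\phi\in C_c^\infty(\R^n)$ equal to $1$ on the unit ball, and let $\hat f(\zeta)=\phi((\zeta-\xi)/r)$.
We take $r$ so small that $(x,\zeta)$ satisfies the assumptions of the lemma for all $\zeta\in\operatorname{supp}\hat f$.
Note that $\|S_xf\|_{L^1}=Ch^{n/2}$, with $C$ independent of $r$ and $\xi$.

The operators $S_x^{-1}PS_x$ converge to $-\Delta+V_0(x)$ on the core $C_c^\infty(\R^n)$, and hence in the strong resolvent sense.
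Since $|\zeta|^2+V_0(x)>0$ on $\operatorname{supp}\hat f$, this gives $\|1_{(-\infty,0]}(P)S_xf\|\to0$.
Put $u(\tau)=e^{-i\tau P/h}S_xf$. By \eqref{sdisp}, for every open set $O\subset\R^n$,
\begin{equation}\label{mass}
\limsup_{R\to\infty}\int_O|u(T)|^2dz\le CT^{-n}|O| .
\end{equation}

We bound the left hand side from below by means of Wigner measures \cite{LP}. Let $a\in C_c^\infty((\R^n\setminus\{0\})\times\R^n)$, and
let $\chi\in C_c^\infty(\R^n\setminus\{0\})$ equal $1$ near the projection of $\operatorname{supp}a$. For $z,y\in\operatorname{supp}\chi$ we have
$$V_R(z)-V_R(y)=\nabla V_0(z)\cdot(z-y)+o(1)|z-y|+O(|z-y|^2).$$
Hence Schur's test gives, in operator norm,
$$\frac ih[P,\chi a(z,hD)\chi]=\chi\big((2\zeta\cdot\nabla_za)(z,hD)-\nabla V_0\cdot(\nabla_\zeta a)(z,hD)\big)\chi+o(1).$$
Along a subsequence, $u(\tau)$ therefore has Wigner measures $\mu_\tau\ge0$ on $(\R^n\setminus\{0\})\times\R^n$. They are weakly continuous in $\tau$
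and solve the Liouville equation of $|\zeta|^2+V_0(z)$, with $\mu_0=\delta_x\otimes(2\pi)^{-n}|\hat f(\zeta)|^2d\zeta$.

Testing this equation with functions transported by the flow, we see that $\mu_T$ dominates the image of $\mu_0$ under the flow at time $T$.
Moreover $\mu_T(O\times\R^n)$ is at most the left hand side of \eqref{mass}. Thus
$$|\{\zeta:\ |\zeta-\xi|<r,\ X(T;x,\zeta)\in O\}|\le CT^{-n}|O| .$$
The image of a small ball $B$ centered at $\xi$ lies in an open set of measure $(|\det\partial_\xi X(T;x,\xi)|+o(1))|B|$.
Letting the radius of $B$ tend to zero, we obtain \eqref{det}.
\hfill$\Box$

\vspace{0.3cm}

\noindent{\bf Proof of Theorem \ref{nodisp}.}
We show that \eqref{det} fails. As in \cite{GVV}, we expand the potential to second order along a ray on which $v$ is extremal.
Let $\omega$ be a critical point of $v$, let $v_0=v(\omega)$, and let $\beta_1,\dots,\beta_{n-1}$ be the eigenvalues of the Hessian of $v$ at $\omega$.
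The curve $z(\tau)\omega$ is a trajectory if $\ddot z=2\sigma v_0z^{-\sigma-1}$.
Along it the linearized equation splits into the radial equation
\begin{equation}\label{rad}
\ddot y_0+2\sigma(\sigma+1)v_0z^{-\sigma-2}y_0=0
\end{equation}
and the transverse equations
\begin{equation}\label{tra}
\ddot y_k+2(\beta_k-\sigma v_0)z^{-\sigma-2}y_k=0,\qquad1\le k\le n-1 .
\end{equation}
The determinant in \eqref{det} is $y_0y_1\cdots y_{n-1}$, where each $y_k$ vanishes at the initial time and has derivative $2$ there.

\vspace{0.2cm}

{\em The case $\max v>0$}

\vspace{0.2cm}

Let $\omega$ be a maximum point. The solution with $z(0)=1$ and $\dot z(0)=0$ exists for all times, stays in $z\ge1$, and has positive energy.
The coefficient in \eqref{rad} is positive. Hence the solution of \eqref{rad} with value $1$ and derivative $0$ at $\tau=0$ is strictly concave as long as it is positive.
It therefore vanishes at two times $\tau_1<0<\tau_2$.
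For the trajectory started at time $\tau_1$, and for $T=\tau_2-\tau_1$, the determinant in \eqref{det} is zero.

\vspace{0.2cm}

{\em The case $n\ge3$, $v\le0$, $v\not\equiv0$}

\vspace{0.2cm}

Let $\omega$ be a minimum point, so that $v_0<0$ and $\beta_k\ge0$. There is a solution of zero energy
$$z(\tau)=c_0\tau^\gamma,\qquad\tau\ge1,\qquad\gamma=\frac2{2+\sigma}\in\Big(\frac12,1\Big).$$
Its data at $\tau=1$ are limits of data with positive energy, so by continuity \eqref{det} would hold for it too.

We have $-2\sigma v_0z^{-\sigma-2}=\gamma(1-\gamma)\tau^{-2}$ and $(\sigma+1)\gamma=2-\gamma$.
Hence \eqref{rad} has the solutions $\tau^{\gamma-1}$ and $\tau^{2-\gamma}$, and $|y_0|\le C\tau^{2-\gamma}$.
The equations \eqref{tra} become $\ddot y_k+\alpha_k\tau^{-2}y_k=0$, with $\alpha_k\ge\gamma(1-\gamma)$.
The roots of $s(1-s)=\alpha_k$ have real part at most $\gamma$, and a double root equals $\frac12<\gamma$. Therefore $|y_k|\le C\tau^\gamma$, and
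$$|y_0y_1\cdots y_{n-1}|\le C\tau^{2+(n-2)\gamma}=o(\tau^n)\quad\hbox{as }\tau\to\infty,$$
because $n\ge3$ and $\gamma<1$. This contradicts \eqref{det}.
\hfill$\Box$

\end{document}
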